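\documentclass[10pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{ABCthm}{Theorem}
\renewcommand{\theABCthm}{\Alph{ABCthm}}
\newtheorem{ABCcor}[ABCthm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\Eoo}{\mathbf{E}_\infty}
\newcommand{\Hm}{\mathrm{H}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Map}{\mathrm{Map}}

\title{Linear bounds for nilpotence via unstable homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
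We show that a class $x$ of order $p^k$ in the $d$th stable stem, $d>0$, satisfies $x^N=0$ for $N=2p^k(d+2)$. For fixed $k\geq 2$, this replaces Nishida's exponential bound by a linear one, the growth predicted by the Hopkins--Smith vanishing conjecture. The stem can moreover be replaced by $p-1$ times the sphere of origin of $x$. With the Cohen--Moore--Neisendorfer theorem, this gives an explicit bound valid for all classes born on a given sphere, and answers a question of Devalapurkar. The main step is a divisibility property of power operations, deduced from homological stability for Thom spectra over symmetric groups. We also disprove, at the prime $2$, the unstable retraction conjecture in Devalapurkar's program for splitting the string orientation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

By Nishida's theorem \cite{nishida}, every class of positive degree in $\pi_\ast\Sph$ is nilpotent. This article concerns the following prediction for the order of nilpotence. Burklund observed in \cite[Section 2]{burklund} that it follows from the conjecture of Hopkins and Smith on the vanishing curve of the Adams--Novikov spectral sequence.

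\begin{conjecture}\label{linear-conj}
Fix a prime $p$. Every $x\in\pi_d\Sph_{(p)}$ with $d>0$ satisfies $x^N=0$ for some $N\leq d^{1+o(1)}$.
\end{conjecture}

Devalapurkar \cite[Section 8, item (2)]{dev} suggested approaching such bounds from the unstable side.

\begin{question}\label{cmn-question}
Does the Cohen--Moore--Neisendorfer exponent theorem give bounds on the order of nilpotence in the stable stems?
\end{question}

Conjecture \ref{linear-conj} is known for classes of order $p$, by the first of the two arguments in \cite{nishida}. If $px=0$, then $x^N$ extends over the $N$th extended power of a Moore spectrum. This extended power agrees with a shift of $\Hm\FF_p$ through a range growing linearly in $N$, so $x^{N+1}=0$ once the range passes $d$. (See \cite{mnn,hahn} for the relation to the Hopkins--Mahowald theorem.)

For classes of order $p^2$ or more, Nishida used a second argument, also presented in \cite[Chapter II]{bmms}. It lowers the order of $x$ by a factor of $p$ at a time, using a power operation and the Kahn--Priddy theorem. The power operation on $x^\ell$ is defined on a Thom spectrum over $BC_p$, which must be untwisted through dimension $d$. Nishida untwists it by James periodicity, and this forces $\ell$ to be exponentially large in $d$. The later nilpotence theorems of Devinatz--Hopkins--Smith \cite{dhs} and Mathew--Naumann--Noel \cite{mnn} are far more general, but state no bound. We know of no linear, or even polynomial, bound in the literature for classes of order $p^2$.

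We show that James periodicity can be avoided. A fixed power of $x$, with exponent linear in the dimension of the skeleton, untwists all of these Thom spectra at once. For $D\geq 0$ and $k\geq 1$, put
\[
w(D)=\left\lfloor \frac{pD}{2p-3}\right\rfloor,\qquad
N(k,D)=p^k+(w(D)+1)\,\frac{p^k-1}{p-1}.
\]

\begin{ABCthm}\label{main-thm}
Let $x\in\pi_d\Sph_{(p)}$ with $d>0$ and $p^kx=0$. Let $D=d$, or let $D=(m-1)(p-1)$ for any $m\geq2$ such that $x$ desuspends to $S^m$.
\begin{enumerate}
\item If $d$ is even, then $x^{N(k,D)}=0$.
\item If $d$ is odd, then $x^2=0$ for $p>2$, and $x^{4D+6}=0$ for $p=2$.
\end{enumerate}
\end{ABCthm}

The two choices of $D$ give the following results.

\begin{ABCcor}\label{linear-cor}
If $x\in\pi_d\Sph_{(p)}$ has order $p^k$ and $d>0$, then $x^{2p^k(d+2)}=0$. In particular, Conjecture \ref{linear-conj} holds for classes of order $d^{o(1)}$.
\end{ABCcor}

\begin{ABCcor}\label{cmn-cor}
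Let $p$ be odd and $n\geq1$. Every class $x$ of positive degree in $\pi_\ast\Sph_{(p)}$ which desuspends to $S^{2n+1}$ satisfies $x^{(2n+2)p^n}=0$, whatever its stem.
\end{ABCcor}

Corollary \ref{cmn-cor} answers Question \ref{cmn-question}. For $k=1$, the bound of Theorem \ref{main-thm} is asymptotically attained by $\beta_1$ as $p\to\infty$ (Example \ref{beta}).

Theorem \ref{main-thm} is a case of a statement about arbitrary $\Eoo$-rings. Let $Y_D$ be the $D$-skeleton of the standard cell structure on $BC_p$. Let $T\in\pi^0(BC_p)$ be the transfer for the trivial subgroup.

\begin{ABCthm}\label{ring-thm}
Let $R$ be a $p$-local $\Eoo$-ring, and let $x\in\pi_dR$ with $d$ even. Suppose that $p^kx=0$, and that $x=\langle T,u\rangle$ for some $u\in R_d(Y_D)$. Then $x^{N(k,D)}=0$.
\end{ABCthm}

\begin{remark}
We do not prove Conjecture \ref{linear-conj} for classes of large order: the bound in Theorem \ref{main-thm} is exponential in $k$. Remark \ref{witt} indicates why the method cannot do better. Nor do we settle the main conjecture of \cite{dev}, that $\mathrm{MString}_{(2)}\to\mathrm{tmf}_{(2)}$ splits.
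\end{remark}

\subsection{The retraction conjecture}

The link between unstable exponents and nilpotence proposed in \cite{dev} passes through Conjecture D(b) of that article. At $p=2$, the conjecture asks for maps $\Omega^2S^{2m+1}\to S^{2m-1}$ of degree $2$ on the bottom cell whose fibers retract off $\Omega^2P^{2m+1}(2)$. Here $m$ is a power of $2$, and $m=4,8$ are the cases used for $\mathrm{bo}$ and $\mathrm{tmf}$. Our proof of Theorem \ref{main-thm} does not use this conjecture, which turns out to be false at $2$.

\begin{ABCthm}\label{retract-thm}
Let $m\geq3$. Let $K$ be the fiber of a $2$-local map $\Omega^2S^{2m+1}\to S^{2m-1}$ of degree $2$ on the bottom cell. Then there is no injection
\[
\Hm_\ast(K;\FF_2)\hookrightarrow \Hm_\ast(\Omega^2P^{2m+1}(2);\FF_2)
\]
commuting with Steenrod operations. In particular, $K$ is not a retract of $\Omega^2P^{2m+1}(2)$, even stably.
\end{ABCthm}

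Thus a hypothesis of Theorems A and C of \cite{dev} fails at the prime $2$. This says nothing about the conclusions of those theorems.

\subsection{Outline}

Section \ref{background} recalls power operations and proves the form of the Kahn--Priddy theorem that we need. Section \ref{thom} contains the new ingredient, Proposition \ref{divisibility}. In Section \ref{proofs} we prove Theorems \ref{ring-thm} and \ref{main-thm} and their corollaries, and discuss sharpness. Section \ref{retraction} proves Theorem \ref{retract-thm} and is independent of the rest. Section \ref{future} lists some questions.

\subsection*{Conventions}

Spectra are localized at $p$. For a space $Y$, the groups $R^\ast(Y)$ and $R_\ast(Y)$ are unreduced, and $\langle-,-\rangle$ is the Kronecker pairing. We write $\pi^\ast$ for stable cohomotopy. A spectrum is \emph{$D$-connected} if its homotopy groups vanish in degrees $\leq D$. The Moore space $P^{r}(2)$ has its top cell in dimension $r$.

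\section{Background, and some classical results}\label{background}

\subsection{Power operations}

Let $R$ be an $\Eoo$-ring and let $\zeta$ be a virtual vector bundle of rank $0$ over a space $Y$. A \emph{$\zeta$-twisted class of degree $e$} is a homotopy class of maps $\Sigma^eY^\zeta\to R$, where $Y^\zeta$ is the Thom spectrum. The Thom diagonal defines a product of twisted classes, under which both twists and degrees add.

Let $\xi$ denote the real regular representation of $C_p$ minus its rank, viewed as a virtual bundle over $BC_p$. Then $(S^e)^{\wedge p}_{hC_p}\simeq\Sigma^{pe}BC_p^{e\xi}$. A class $z\in\pi_eR$ therefore has a total power operation $P(z)$, which is an $e\xi$-twisted class of degree $pe$ on $BC_p$. It is natural for maps of $\Eoo$-rings.

\begin{lemma}\label{power}
For classes $z,z'$ of even degree, the following hold.
\begin{enumerate}
\item $P(0)=0$ and $P(zz')=P(z)P(z')$.
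\item The restriction of $P(z)$ to a point is $z^p$.
\item For an integer $a\geq0$, we have $P(a)=a+\frac{a^p-a}{p}\,T$ in $R^0(BC_p)$.
\end{enumerate}
\end{lemma}

These facts are standard; see \cite[Chapters I and II]{bmms}. For (3), recall that a finite $G$-set $U$ determines a class in $\pi^0(BG)$, namely the transfer of $1$ along the associated covering. This gives a ring map from the Burnside ring of $G$ to $\pi^0(BG)$. The class $P(a)$ comes from the $C_p$-set of $p$-tuples in a set with $a$ elements. That $C_p$-set consists of $a$ fixed points and $(a^p-a)/p$ free orbits.

\subsection{The transfer and the sphere of origin}

The following unstable form of the Kahn--Priddy theorem \cite{kahn-priddy} is well known to experts. We give a proof, following Segal's method \cite{segal-operations}, in order to keep track of the skeleton.

\begin{prop}\label{kp}
Let $x\in\pi_d\Sph$ with $d>0$, and let $D$ be as in Theorem \ref{main-thm}. Then $x=\langle T,u\rangle$ for some $u\in\pi_d(\Sigma^\infty_+Y_D)$.
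\end{prop}

\begin{proof}
Every class in $\pi_d(\Sigma^\infty_+BC_p)$ comes from the $d$-skeleton, and $x$ desuspends to some sphere. It therefore suffices to treat $D=(m-1)(p-1)$. After multiplying $x$ by a $p$-local unit, we may represent a desuspension by a based map $g:S^d\to\Omega^m_0S^m$. Let $e\in\pi^0(\Omega^m_0S^m)$ be the class of the map $\Omega^m_0S^m\to QS^0$, so that $g^\ast e=x$.

Let $C_r=\Conf_r(\RR^m)/\Sigma_r$, and let $T_r\in\pi^0(C_r)$ be the class of the tautological $r$-sheeted covering. The Pontryagin--Thom maps $C_r\to\Omega^m_rS^m\simeq\Omega^m_0S^m$ pull $e$ back to $T_r-r$. They induce a homology isomorphism in the colimit over $r$, by \cite{segal-config}, and hence a stable equivalence. So for some multiple $r$ of $p$, the stable class of $g$ lifts to a class $z\in\pi_d(\Sigma^\infty C_r)$.

Products of reduced classes vanish on $S^d$. Consequently $\langle (T_r-r)^i,z\rangle$ equals $x$ for $i=1$ and vanishes for every other $i\geq0$. For any polynomial $F\in\Z[t]$, it follows that
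\[
\langle F(T_r),z\rangle=F'(r)\,x.
\]
Take $F(t)=t(t-1)\cdots(t-p+1)$. Then $F'(r)\equiv\pm(p-1)!$ modulo $p$, so $F'(r)$ is a $p$-local unit.

Let $E\to C_r$ be the covering whose fiber over a configuration is the set of its ordered $p$-tuples of distinct points. Comparing numbers of fixed points in the Burnside ring of $\Sigma_r$ shows that $F(T_r)$ is the class of $E$. The group $C_p$ acts freely on $E$ by cyclically permuting the tuple. Let $z'\in\pi_d(\Sigma^\infty_+E/C_p)$ be the transfer of $z$ along $E/C_p\to C_r$. Transitivity of transfers gives
\[
F'(r)\,x=\langle T,z'\rangle,
\]
where $T$ is pulled back along the map $E/C_p\to BC_p$ classifying $E\to E/C_p$.

This classifying map factors through $\Conf_p(\RR^m)/C_p$. The space $\Conf_p(\RR^m)$ is $\Sigma_p$-homotopy equivalent to a free $\Sigma_p$-complex of dimension $(m-1)(p-1)$; see \cite{bz}. The classifying map therefore deforms into $Y_D$, and we may take $u$ to be the image of $z'/F'(r)$.
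\end{proof}

\section{Some Thom spectra}\label{thom}

\subsection{Thom spectra over symmetric groups}

Fix an even integer $d$.

\begin{notation}
Let $A$ be the free $\Eoo$-ring on a class $x$ of degree $d$. It is graded by weight:
\[
A=\bigoplus_{v\geq0}\Sigma^{vd}A_v,\qquad A_v=\Sigma^{-vd}(S^d)^{\wedge v}_{h\Sigma_v}.
\]
Thus $A_v$ is the Thom spectrum over $B\Sigma_v$ of $d$ copies of the permutation representation, normalized to have rank $0$. The multiplication of $A$ gives pairings $A_v\wedge A_{v'}\to A_{v+v'}$. Multiplication by $x$ gives the map $A_{v-1}\to A_v$ induced by $\Sigma_{v-1}\subseteq\Sigma_v$.
\end{notation}

The next lemma is the $p$-local form of Nakaoka's stability theorem \cite{nakaoka}. Reading stability as a connectivity estimate for a ring modulo its stabilizing class is the point of view of \cite{gkrw}.

\begin{lemma}\label{stability}
Let $w=w(D)$. For every $v\geq w$, the cofiber of $x^{v-w}:A_w\to A_v$ is $D$-connected.
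\end{lemma}

\begin{proof}
Since $d$ is even, the bundles are oriented. The Thom isomorphism identifies the map on homology induced by $A_{v-1}\to A_v$ with the map induced by $B\Sigma_{v-1}\to B\Sigma_v$.

By \cite[Chapter I]{clm}, the ring $\bigoplus_v\Hm_\ast(B\Sigma_v;\FF_p)$ is free graded-commutative. Its generators are the class $[1]$, of weight $1$ and degree $0$, together with certain iterated Dyer--Lashof operations on $[1]$.

A generator involving one operation has weight $p$ and degree at least $2p-3$. Each further operation multiplies the weight by $p$, and multiplies the degree by at least $p$. So every generator other than $[1]$ satisfies
\[
\text{degree}\ \geq\ \frac{2p-3}{p}\cdot\text{weight},
\]
and so does every monomial in those generators.

Multiplication by $[1]$ is injective, and these monomials span its cokernel. Hence $A_v/A_{v-1}$ has no mod $p$ homology in degrees less than $v(2p-3)/p$. It is connective and of finite type, so it has no homotopy in those degrees either.

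If $v\geq w+1$, then $v(2p-3)/p>D$ by the definition of $w(D)$. The cofiber in the statement is a finite extension of such spectra $A_v/A_{v-1}$, so it is $D$-connected.
\end{proof}

\subsection{Divisibility of power operations}

The point of the following proposition is that $w$ does not depend on $\ell$ or on $d$.

\begin{prop}\label{divisibility}
Let $R$ be an $\Eoo$-ring, and let $x\in\pi_dR$ with $d$ even. Let $w=w(D)$ and $\ell\geq1$. Then there is a $(-\ell d\xi)$-twisted class $\omega$ of degree $wd$ on $Y_D$ such that
\[
\omega\cdot P(x^\ell)=x^{p\ell+w}\quad\text{in }R^\ast(Y_D).
\]
\end{prop}

\begin{proof}
By naturality, we may assume that $R=A$ and that $x$ is its generator. Write $Y=Y_D$ and $\zeta=\ell d\xi$. The class $P(x^\ell)$ has weight $p\ell$, so it is represented by a map $Y^\zeta\to A_{p\ell}$. Multiplication by this map defines
\[
\Phi:\Map(Y^{-\zeta},A_w)\longrightarrow\Map(\Sigma^\infty_+Y,A_{w+p\ell}),
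\]
where $\Map$ denotes the mapping spectrum. It suffices to show that $\Phi$ is surjective on $\pi_0$. Indeed, we can then take $\omega$ to be a preimage of the constant class $x^{p\ell+w}$.

The map $\Phi$ is obtained by taking sections of a map of local systems of spectra on $Y$. At a point $y$, this map is
\[
\Map(S^{-\zeta_y},A_w)\longrightarrow A_{w+p\ell}.
\]
Choose a trivialization of $\zeta_y$. By Lemma \ref{power}(2), the map at $y$ is then equivalent to $x^{p\ell}:A_w\to A_{w+p\ell}$. Its cofiber is $D$-connected by Lemma \ref{stability}.

So the cofiber of $\Phi$ is the spectrum of sections of a local system of $D$-connected spectra on a complex of dimension $D$. An induction over the cells shows that this spectrum is $0$-connected. Hence $\Phi$ is surjective on $\pi_0$.
\end{proof}

\begin{remark}
James periodicity trivializes $Y_D^\zeta$ over the sphere spectrum, but only when $\ell d$ is divisible by a power of $p$ whose exponent is linear in $D$. Proposition \ref{divisibility} trivializes it only after multiplication by $x^w$. For a nilpotence argument, this weaker statement is enough.
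\end{remark}

\section{Nilpotence}\label{proofs}

\subsection{The proof of Theorem \ref{ring-thm}}

Let $R$, $x$ and $u$ be as in the theorem, and put $w=w(D)$. The argument has three steps. The first is Nishida's, and the second is where Proposition \ref{divisibility} enters.

\subsubsection*{Step 1}
Suppose that $p^jx^\ell=0$ for some $j,\ell\geq1$. Applying $P$ and using Lemma \ref{power}, we find
\begin{equation}\label{twisted}
(p^j+cT)\cdot P(x^\ell)=0,\qquad c=\frac{p^{jp}-p^j}{p}=p^{j-1}\bigl(p^{j(p-1)}-1\bigr).
\end{equation}
Note that $c$ is a $p$-local unit times $p^{j-1}$.

\subsubsection*{Step 2}
Restrict \eqref{twisted} to $Y_D$, and multiply it by the class $\omega$ of Proposition \ref{divisibility}. This gives the untwisted relation
\[
(p^j+cT)\,x^{p\ell+w}=0\quad\text{in }R^\ast(Y_D).
\]
The term $p^jx^{p\ell+w}$ vanishes, because $p^jx^\ell=0$. Therefore $p^{j-1}x^{p\ell+w}\,T=0$. Pairing with $u$ and using $\langle T,u\rangle=x$, we conclude that
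\begin{equation}\label{step}
p^jx^\ell=0\quad\Longrightarrow\quad p^{j-1}x^{p\ell+w+1}=0.
\end{equation}

\subsubsection*{Step 3}
Define $\ell_0=1$ and $\ell_{i+1}=p\ell_i+w+1$. Since $p^kx=0$, induction using \eqref{step} shows that $p^{k-i}x^{\ell_i}=0$ for $0\leq i\leq k$. Solving the recursion gives
\[
\ell_k=p^k+(w+1)(1+p+\cdots+p^{k-1})=N(k,D).
\]
This proves Theorem \ref{ring-thm}. \qed

\subsection{The stable stems}

\begin{proof}[Proof of Theorem \ref{main-thm}]
By Proposition \ref{kp}, we have $x=\langle T,u\rangle$ for a class $u$ on $Y_D$. If $d$ is even, apply Theorem \ref{ring-thm} with $R=\Sph_{(p)}$.

If $d$ is odd, then $2x^2=0$ by graded commutativity, which settles the case $p>2$. For $p=2$, we have $x^2=\langle T,xu\rangle$, so Theorem \ref{ring-thm} applies to $x^2$ with $k=1$. Here $w(D)=2D$ and $N(1,D)=2D+3$. Hence $x^{4D+6}=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{linear-cor}]
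We may assume that $k\geq1$. Take $D=d$. Since $w(d)\leq2d$, we have $N(k,d)\leq p^k(2d+2)$. Also $4d+6\leq 2\cdot2^k(d+2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cmn-cor}]
For odd $p$, the $p$-torsion in $\pi_\ast S^{2n+1}$ is killed by $p^n$, by \cite{cmn,neisendorfer}. So we may take $k=n$ and $D=2n(p-1)$ in Theorem \ref{main-thm}. Since $p\leq2p-3$, we have $w(D)\leq D$, and hence
\[
N(n,D)\leq p^n\left(1+\frac{2n(p-1)+1}{p-1}\right)\leq(2n+2)p^n.\qedhere
\]
\end{proof}

\begin{example}
Let $p\geq5$. Every class of positive degree which desuspends to $S^3$ has order dividing $p$, and $w(2p-2)=p$. Theorem \ref{main-thm} therefore gives $x^{2p+1}=0$ for all such classes.
\end{example}

\begin{remark}
Step 2 also shows that $p^{k-1}x^{p+w(D)}$ annihilates \emph{every} class of positive degree which desuspends to $S^m$. Here $x$ is any class of even degree with $p^kx=0$, and $D=(m-1)(p-1)$.
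\end{remark}

\subsection{Remarks on sharpness}

\begin{example}\label{beta}
For odd $p$, the class $\beta_1$ has order $p$ and degree $d=2p^2-2p-2$. Theorem \ref{main-thm} with $D=d$ gives $\beta_1^N=0$ for some $N\leq p^2+2p$. On the other hand, $\beta_1^{(p-1)^2}\neq0$, by the Hopkins--Miller computation of $\pi_\ast EO_{p-1}$; see \cite{nave}. The ratio of these two exponents tends to $1$. So no bound that is uniform in $p$ can be sublinear in $d$.
\end{example}

\begin{remark}\label{witt}
The implication \eqref{step} is a relative of the proof that torsion elements of a $\theta$-ring are nilpotent, which is used in \cite{mnn}. In that algebraic setting the factor $p^k$ cannot be removed. Let $x=[\tau]$ be the Teichm\"uller element of $W(\FF_p[\tau]/\tau^{p^k})$. Then
\[
p^kx=V^k[\tau^{p^k}]=0,\qquad\text{but}\qquad x^{p^k-1}\neq0.
\]
We therefore expect that a proof of Conjecture \ref{linear-conj} for classes of large order needs input beyond the hypotheses of Theorem \ref{ring-thm}.
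\end{remark}

\section{The retraction conjecture at the prime 2}\label{retraction}

In this section $p=2$ and $m\geq3$. Homology has coefficients in $\FF_2$ unless stated otherwise.

\subsection{Two homology calculations}

\begin{lemma}\label{fiber}
Let $K$ be as in Theorem \ref{retract-thm}. Then $\Hm_{4m-1}(K)\neq0$, and $\Sq^1_\ast$ is injective on $\Hm_{4m-3}(K)$.
\end{lemma}

\begin{proof}
Consider the Serre spectral sequence of the principal fibration
\[
\Omega S^{2m-1}\to K\to\Omega^2S^{2m+1}.
\]
It is a module over $\Hm_\ast(\Omega S^{2m-1};\Z_{(2)})=\Z_{(2)}[y]$, where $|y|=2m-2$. In degrees at most $4m-1$, the mod $2$ homology of the base has one class in each of the degrees $0$, $2m-1$, $4m-2$ and $4m-1$.

A differential on the class in degree $4m-1$ would have to land in fiber degree $2m-1$ or $4m-2$. Neither is a multiple of $2m-2$, since $m\geq3$. So this class survives, and $\Hm_{4m-1}(K)\neq0$.

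Now use $\Z_{(2)}$-coefficients, and let $e$ generate the homology of the base in degree $2m-1$. The hypothesis on the bottom cell says that $d(e)=2y$, and so $d(ey)=2y^2$. The only generator in total degree $4m-4$ is $y^2$, and the only one in total degree $4m-3$ is $ey$. It follows that $\Hm_{4m-4}(K;\Z_{(2)})\cong\Z/2$, so $\Sq^1_\ast$ is nonzero on $\Hm_{4m-3}(K)$. That group has dimension at most $1$, so $\Sq^1_\ast$ is injective on it.
\end{proof}

\begin{lemma}\label{moore}
The group $\Hm_{4m-1}(\Omega^2P^{2m+1}(2))$ has a unique nonzero element $z$. It satisfies $\Sq^2_\ast z\neq0$ and $\Sq^1_\ast\Sq^2_\ast z=0$.
\end{lemma}

\begin{proof}
Write the space as $\Omega^2\Sigma^2P^{2m-1}(2)$. Let $u$ and $v$ be the classes of $P^{2m-1}(2)$ in degrees $2m-2$ and $2m-1$, so that $\Sq^1_\ast v=u$. Classes of weight at least $3$ have degree at least $6m-6\geq4m$. By \cite[Chapter III]{clm}, a basis in weight $2$ is given by the following table, where $[u,v]$ is the Browder bracket.
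\[
\begin{array}{c|cccc}
\text{degree}&4m-4&4m-3&4m-2&4m-1\\ \hline
\text{basis}&u^2&uv,\ Q^{2m-1}u&v^2,\ [u,v]&Q^{2m}v
\end{array}
\]
Thus $z=Q^{2m}v$.

The map to $QP^{2m-1}(2)$ is injective on homology in degrees $4m-4$ and $4m-3$. We may therefore compute with the Nishida relations for infinite loop spaces \cite[Chapter I]{clm}:
\[
\Sq^2_\ast Q^{2m}v=\binom{2m-2}{2}Q^{2m-2}v+Q^{2m-1}\Sq^1_\ast v=Q^{2m-1}u.
\]
The first term vanishes because $2m-2<|v|$. Finally, $\Sq^1_\ast Q^{2m-1}u=(2m-2)Q^{2m-2}u=0$.
\end{proof}

\subsection{The proof of Theorem \ref{retract-thm}}

Suppose that $i$ is an injection commuting with Steenrod operations. By Lemma \ref{fiber}, there is a nonzero class $a\in\Hm_{4m-1}(K)$. By Lemma \ref{moore}, we must have $i(a)=z$. Then $\Sq^2_\ast a$ is a nonzero element of $\Hm_{4m-3}(K)$ killed by $\Sq^1_\ast$. This contradicts Lemma \ref{fiber}. \qed

\section{Future directions}\label{future}

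\begin{enumerate}
\item The proof of Theorem \ref{main-thm} never uses that $x$ vanishes in complex bordism. Can this fact be used to remove the factor $p^k$?

\item Proposition \ref{divisibility} concerns powers of a single class. Is there a linear bound for products of distinct classes of bounded order and bounded sphere of origin?

\item The obstruction in Lemma \ref{moore} is special to the prime $2$. Our argument leaves open whether $\Omega^2S^3\langle3\rangle$ retracts off $\Omega^2P^{2p+1}(p)$ for odd $p$.

\item By Theorem \ref{retract-thm}, a splitting of $\mathrm{MString}_{(2)}\to\mathrm{tmf}_{(2)}$ cannot come from the retraction proposed in \cite{dev}. Does some other unstable construction produce one?
\end{enumerate}

\end{document}
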